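# Spatially quasi-periodic steady gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional steady water wave problem, with gravity and without surface tension or vorticity, has spatially quasi-periodic solutions in finite and in infinite depth. They bifurcate in analytic families from Stokes waves of finite amplitude, and almost all of them have no axis of symmetry. In deep water every Diophantine pair of wave numbers occurs. The proof uses no numerical computation.

## 1. Introduction

With gravity normalised to 1, a steady wave is a solution of

$$\Delta\psi=0\ \text{ in } -d<Y<\eta(X),\qquad \psi=0,\quad \tfrac12|\nabla\psi|^2+Y=\text{const}\ \text{ on } Y=\eta(X).\tag{1}$$

Here $\psi$ is constant on $Y=-d$, or $\nabla\psi\to(0,c)$ as $Y\to-\infty$ if $d=\infty$. A *Stokes wave* is an even periodic solution that is monotone between crest and trough.

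### Previous results

To my knowledge, all nontrivial solutions of (1) previously proved to exist are periodic or solitary; see the survey [H]. The most complicated ones are subharmonic waves. They were computed by Chen and Saffman [CS], and constructed by Buffoni, Dancer and Toland [BDT] in deep water and by Kozlov [K1] in finite depth.

Baesens and MacKay [BM] explained these bifurcations by spatial dynamics. They used numerical evidence and assumed a centre manifold and a nondegeneracy condition. Wilkening and Zhao [WZ1] computed quasi-periodic solutions of (1) bifurcating from steep Stokes waves, and in [WZ2] they list the rigorous existence of quasi-periodic travelling waves as an open problem.

*With surface tension*, quasi-periodic steady waves were constructed by Iooss and Kirchgässner [IK] in finite depth, and recently by He, Xiao and Cao [HXC] in deep water for the wave number ratio $\sqrt2$. These families start from two positive roots of the dispersion relation. For (1) there is at most one root, so that mechanism is unavailable.

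Non-symmetric gravity waves are known *with vorticity* [KL]. The time-quasi-periodic waves of [BBHM, FG] are periodic in space and are not steady.

### New results

Call $\kappa$ *Diophantine* if $|j_1+\kappa j_2|\ge c|j|^{-\tau}$ on $\mathbb Z^2\setminus\{0\}$ for some $c>0$, $\tau\ge1$. A periodic wave has *conformal depth* $h$ if its fluid domain is the conformal image of a strip of width $h$, with one period corresponding to length $2\pi$.

**Theorem 1.** For each $h\in(0,\infty]$ there is a set $\mathcal E_h\subset(0,\frac12)$, with no accumulation point in $(0,\frac12)$, such that the following holds for every Diophantine $\kappa\in(0,\frac12)\setminus\mathcal E_h$. There are numbers $k_\epsilon>0$ and even functions $H_\epsilon$ on $\mathbb T^2$, real-analytic in $(\epsilon,\theta)$ for $|\epsilon|<\epsilon_0$, such that:

1. For every $\theta^0\in\mathbb T^2$, the function $\eta(X)=H_\epsilon(\theta^0+k_\epsilon(1,\kappa)X)$ is the surface of a solution of (1) without stagnation points. The depth is infinite exactly when $h=\infty$, and then $k_\epsilon=1$.
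2. For $\epsilon=0$ this is a translate of a Stokes wave of conformal depth $h$.
3. For $\epsilon\ne0$ the Fourier support of $H_\epsilon$ generates $\mathbb Z^2$. In particular $\eta$ is quasi-periodic and not periodic. For almost every $\theta^0$ it has no vertical axis of symmetry.

**Corollary 2.** If $k_2/k_1$ is Diophantine, there are steady gravity waves on deep water whose frequency module is exactly $\mathbb Zk_1+\mathbb Zk_2$. For every finite mean depth there are steady gravity waves whose frequency module is a multiple of this one.

I do not know whether $\mathcal E_h$ is empty. The existence of non-symmetric *periodic* solutions of (1) is not addressed here.

### Method

The strategy comes from Poláčik and Valdebenito [PV], who treat semilinear elliptic equations. One linearises at a nontrivial solution to gain a second spatial frequency. One then replaces the KAM twist condition by an external parameter that moves the linear frequencies, a device going back to Moser [M]. Here the parameter is the position on the global Stokes branch.

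Two further ingredients are needed.

- Large Stokes waves are not explicit. In §3, nodal arguments show that exactly one simple pair of Floquet multipliers travels along the unit circle from $1$ to $-1$.
- The centre manifold reduction of [PV] is unavailable in deep water. In §4 we run the KAM iteration directly on the nonlocal equation.

## 2. The Stokes branch

### 2.1. Babenko's equation

Let $S=\{\alpha+i\beta:-h<\beta<0\}$ and $D=-i\partial_\alpha$. Put

$$m(\xi)=\xi\coth(h\xi)\quad(m(\xi)=|\xi|\text{ if }h=\infty),\qquad K=m(D).$$

Brackets $\langle\cdot\rangle$ denote mean values. In this subsection, functions of $\alpha$ are real trigonometric series with $\sum(1+|\xi|)|u_\xi|<\infty$. If $\tilde u$ is the bounded harmonic extension of $u$ to $S$ that vanishes on the bottom, then $\tilde u_\beta=Ku$ on the top. Conditions on the bottom are void when $h=\infty$.

Let $\mathcal H$ be the algebra of bounded holomorphic functions on $S$ that are continuous on $\bar S$ and real on the bottom. We identify them with their traces on the top. Then $Ku+iu'\in\mathcal H$, and an element of $\mathcal H$ with real trace is constant.

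Given $y$, let $z$ be holomorphic with $\operatorname{Im}z=\beta+\tilde y$. On the top, $z'=x'+iy'$ with $x'=1+Ky$. Set

$$M(u,v)=uKv+vKu+K(uv),\qquad F(y)=y+\tfrac12M(y,y).$$

Babenko's equation is

$$F(y)=\mu,\qquad \mu\text{ constant}.\tag{2}$$

Its linearisation is the symmetric operator $L=I+M(y,\cdot)$. Direct computation gives

$$y\,\overline{z'}=F(y)-G,\qquad G=K(y^2/2)+i(y^2/2)'\in\mathcal H.\tag{3}$$

Multiplying by $z'$, we see that (2) implies $y|z'|^2=-B$ for a constant $B$. Conversely, if $y|z'|^2=-B$ and $1/z'\in\mathcal H$, then $F(y)=G-B/z'$ is constant.

Suppose (2) holds, $y<0$ and $\inf_S\operatorname{Re}z'>0$. Then $z$ is injective and maps the top onto a graph, and $\psi=\sqrt{2B}\,\beta\circ z^{-1}$ solves (1).

### 2.2. The global branch

Nekrasov's equation for an odd $2\pi$-periodic function $\Theta$ is

$$K\Theta=\frac{\sin\Theta}{3N},\qquad N(\alpha)=\nu+\int_0^\alpha\sin\Theta .\tag{4}$$

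The next result is essentially known [KN, A, BT, CSV]. We derive the form we need.

**Proposition 3.** There is a continuous curve $(\nu_s,\Theta_s)\in(0,\infty)\times H^5(\mathbb T)$, $s\ge0$, of solutions of (4), which has a real-analytic reparametrisation near each point. It satisfies $\nu_0=1/(3m(1))$, $\Theta_s=s\sin\alpha+O(s^2)$ and $\inf\nu_s=0$. For $s>0$ we have $0<\Theta_s\le\pi/3$ on $(0,\pi)$.

*Proof.* We use analytic global bifurcation in a cone [BT, Theorems 9.1.1 and 9.2.2]. It applies to an analytic Fredholm equation of index zero on an open set $U$, whose closed bounded solution sets are compact, under three conditions:

- a branch bifurcating at a simple eigenvalue lies in a closed cone and has nonconstant parameter;
- no other kernel direction at a trivial solution lies in the cone;
- the nontrivial solutions in the cone form a relatively open set of solutions.

The conclusion is that the branch extends to a locally analytic curve of nontrivial solutions in the cone, which leaves every compact subset of $U$.

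Take the parameter $\log\nu$, the set $U=\{N>0,\ |\Theta|<\pi/2\}$, and the cone $\{\Theta\ge0\text{ on }[0,\pi]\}$. Since $K^{-1}$ gains a derivative, the Fredholm and compactness hypotheses hold. The kernels at $\Theta=0$ are spanned by $\sin j\alpha$, at $3\nu m(j)=1$.

For a nontrivial solution in the cone, testing (4) with $\sin\alpha$ gives

$$\nu<\frac1{3m(1)},\qquad N(\pi)\ge\frac{2}{3\pi m(1)}.\tag{5}$$

The maximum principle and the Hopf and Serrin boundary lemmas give $\Theta>0$ on $(0,\pi)$ and $\Theta'(0)>0>\Theta'(\pi)$. These are open conditions, so the theorem applies.

To prove the bound $\pi/3$, put $f=K\Theta$ and $r=\sin\Theta/\alpha$. We claim that on $(0,\pi]$ the closed condition $\alpha\Theta'\le\Theta$ is equivalent to

$$(f/\alpha)'\le-c\alpha\quad\text{for some }c>0.\tag{6}$$

The first condition gives $r'\le0$. Then (6) follows from $(f/\alpha)'=r'/(3N)-\alpha r^2/(3N^2)$ and $r'(\pi)<0$.

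Conversely, $\Upsilon=\tilde\Theta-\alpha\tilde\Theta_\alpha$ solves $\Delta\Upsilon=2\Upsilon_\alpha/\alpha$ in $\Omega=(0,\pi)\times(-h,0)$. It is nonnegative on the sides and vanishes at depth $h$. By (6), $\Upsilon_\beta>0$ on the top. Hence $\Upsilon\ge0$, which proves the claim.

Condition (6) is open among odd $C^3$ functions and holds for small $s>0$. It therefore holds for all $s>0$. Now $r'\le0$ gives $N>\alpha^2r/2$, so $f<2/(3\alpha)$. Comparison in $\Omega$ with the harmonic function $\frac23\arctan(\alpha/|\beta|)$ gives $\Theta\le\pi/3$.

Finally, if $\inf\nu_s>0$, bootstrapping in (4) would confine the curve to a compact subset of $U$. ∎

By (4), $-\frac13\log N-i\Theta\in\mathcal H$. Define

$$y_s=-\tfrac32\lambda N^{2/3},\qquad \lambda^{-1}=\langle N^{-1/3}\cos\Theta\rangle+\tfrac3{2h}\langle N^{2/3}\rangle .$$

Then $z'=\lambda N^{-1/3}e^{-i\Theta}$, because both sides lie in $\mathcal H$ and have the same imaginary part and the same mean. Hence $y_s|z'|^2$ is constant and $y_s$ solves (2). Also $y_s<0$ and $\inf\operatorname{Re}z'>0$. These are the Stokes waves. They are real-analytic by Lewy's regularity theorem [L].

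### 2.3. Plotnikov's transformation

At a Stokes wave let $L_\xi=e^{-i\xi\alpha}Le^{i\xi\alpha}$, acting on $2\pi$-periodic functions. Its Fourier matrix is real and symmetric. Its kernel dimension is even and 1-periodic in $\xi$.

Fix $\xi\notin\mathbb Z$. On functions with frequencies in $\pm\xi+\mathbb Z$, define

$$\mathcal C=\partial_\alpha^{-1}K,\qquad Pv=x'v+y'\mathcal Cv,\qquad q=\frac{\cos\Theta}{3N}-\Theta'.$$

**Lemma 4** (cf. [P, BDT]). $P$ is invertible, and $P^*LP=-2B(K-q)$.

*Proof.* It suffices to treat smooth real $v$. An element of $\mathcal H$ with these frequencies satisfies $\operatorname{Re}=\mathcal C\operatorname{Im}$. So for $u=Pv$ we have

$$Z:=\mathcal Cu+iu=z'(\mathcal Cv+iv),$$

and division by $z'$ inverts $P$. Linearising (3) and multiplying by $z'$ gives

$$z'Lu=R+\big[z'\big(K(yu)+i(yu)'\big)+BZ'/z'\big],\qquad R=|z'|^2u-2B\operatorname{Re}(Z'/z').$$

The bracket lies in $\mathcal H$ and $R$ is real. Therefore $P^*Lu=x'Lu-\mathcal C(y'Lu)=R$. Finally,

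$$\operatorname{Re}(Z'/z')=Kv+(\log|z'|)'\mathcal Cv+\Theta'v,$$

while $|z'|^2y'=2B(\log|z'|)'$ and $|z'|^2x'=2B\cos\Theta/(3N)$. Substitution gives $R=-2B(K-q)v$. ∎

## 3. The Floquet spectrum along the branch

**Theorem 5.** There are $s^\dagger\in(0,\infty)$ and a continuous function $\varkappa:[0,s^\dagger]\to[0,\frac12]$, with $\varkappa(0)=0$ and $\varkappa^{-1}(\frac12)=\{s^\dagger\}$, with the following property. For $s<s^\dagger$ and $0<\xi\le\frac12$, the operator $L_\xi$ at $y_s$ has a kernel if and only if $\xi=\varkappa(s)$. That kernel is spanned by one function $\Phi$, and

$$\langle\bar\Phi\,(\partial_\xi L_\xi)\Phi\rangle\ne0 .\tag{7}$$

### 3.1. A quadratic form on half a period

Let $\Sigma_0,\Sigma_\pi$ be the vertical sides of $\Omega=(0,\pi)\times(-h,0)$. Let $V$ be the Hilbert space of functions vanishing on the bottom, with norm

$$\|v\|^2=\int_\Omega|\nabla v|^2+\int_0^\pi|v(\alpha,0)|^2d\alpha .$$

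Define

$$Q(v)=\int_\Omega|\nabla v|^2-\int_0^\pi q\,|v(\alpha,0)|^2d\alpha .$$

This form differs from $\|v\|^2$ by a compact form. Let $V_1$ and $V_2$ consist of the functions vanishing on $\Sigma_\pi$ and on $\Sigma_0$, respectively. Then $V_1+V_2=V\cap H^1(\Omega)$, which is dense in $V$.

Call $v$ a *solution* if $Q(v,\cdot)=0$ on $V_1\cap V_2$. This means $\Delta v=0$, with $v_\beta=qv$ on the top. The function $q$ is even about $0$ and $\pi$. So a solution with zero Dirichlet or Neumann data on a side extends across that side by reflection, and is smooth up to it, corners included.

Put $\phi=s^{-1}\operatorname{Im}(1/z')$, extended by continuity to $s=0$. This function is positive in $\Omega$ and vanishes on both sides. It is a solution, since $\partial_\alpha(N^{1/3}\cos\Theta)=qN^{1/3}\sin\Theta$. By Hopf's lemma, $\phi_\alpha>0$ on the open side $\Sigma_0$ and $\phi_\alpha<0$ on the open side $\Sigma_\pi$. Set

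$$\ell_0(v)=\int_{\Sigma_0}|\phi_\alpha|v,\qquad \ell_\pi(v)=\int_{\Sigma_\pi}|\phi_\alpha|v .$$

These functionals are bounded on $V$, because $\phi_\alpha$ decays exponentially when $h=\infty$. Green's formula gives

$$Q(\phi,\cdot)=-\ell_0-\ell_\pi .\tag{8}$$

Let $V_c=\ker\ell_0\cap\ker\ell_\pi$. By (8), $Q$ descends to

$$\mathcal X=V_c/\mathbb R\phi,\qquad \mathcal X_i=(V_i\cap V_c)/\mathbb R\phi .$$

Let $\lambda_1(s)\le\lambda_2(s)$ be the first two min-max values of $Q(v)/\|v\|^2$ on $V_c\cap\phi^\perp$. They are continuous in $s$.

Call $s$ *good* if $Q$ is positive definite, and hence coercive, on $\mathcal X_1$ and on $\mathcal X_2$. This is an open condition.

**Lemma 6.** $\lambda_1(0)>0$, and $\lambda_2(s)<0$ for some $s$.

The second statement is a form of the known growth of the Morse index [P, BDT].

*Proof.* At $s=0$ we have $q=m(1)$, and $\phi$ is a multiple of $\chi(\beta)\sin\alpha$, where $\chi''=\chi$, $\chi(0)=1$ and $\chi'(0)=q$. Write $v=a(\alpha)\chi+w$ with $\int w\chi\,d\beta=0$, and put $w_0=w(\cdot,0)$. Integration by parts gives

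$$Q(v)=\|\chi\|_{L^2}^2\int_0^\pi(a'^2-a^2+w_0^2)+\int_\Omega\big(w_\alpha^2+(w-w_0\chi)_\beta^2\big).$$

On $V_c$ we have $a(0)=a(\pi)=0$. So $Q\ge0$ there, with equality only on $\mathbb R\phi$.

For the second statement let $\varrho=-\log|z'|$. This function is harmonic, with zero normal derivative on the sides and the bottom. On the top,

$$\varrho'=\frac{\sin\Theta}{3N}>0,\qquad \varrho_\beta=-\Theta',\qquad q=\varrho'\cot\Theta-\Theta'.$$

Let $I_s$ be the interval of values of $\varrho$ on the part of the open top where $N<h/12$. By (5) and $\inf\nu_s=0$, the lengths of the intervals $I_s$ are unbounded.

Let $G\in C_c^\infty(I_s)$ and $\mathcal G'=G'^2$. Green's formula gives

$$\int_\Omega|\nabla G(\varrho)|^2=-\int_0^\pi\mathcal G(\varrho)\Theta'd\alpha=\int\Theta G'^2d\varrho .$$

Let $v\in V$ be the harmonic extension of $G(\varrho(\cdot,0))$. Since $m(\xi)-\xi\tanh h\xi\le1/h$, its Dirichlet integral exceeds the one above by at most $h^{-1}\int_0^\pi G^2d\alpha$. On the support of $G$ we have $1/h\le\frac12\varrho'\cot\Theta$. Using $\Theta\le\pi/3$, we get

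$$Q(v)\le\int\big(\Theta G'^2-2\Theta GG'-\tfrac12G^2\cot\Theta\big)d\varrho\le\int\big(10G'^2-\tfrac18G^2\big)d\varrho .$$

For long $I_s$ this is negative on a four-dimensional space, which meets $V_c$ in dimension at least two. ∎

### 3.2. The Floquet problem is linear in $\cos\pi\xi$

For good $s$, give $\mathcal X_i$ the inner product $Q$. Define $T:\mathcal X_2\to\mathcal X_1$ by $Q(Tg,f)=Q(g,f)$ for all $f\in\mathcal X_1$. It fixes $\mathcal X_1\cap\mathcal X_2$, so $\|T\|\ge1$.

**Lemma 7.** Let $s$ be good, with $\lambda_2\ge0$. Then $\|T\|>1$ if and only if $\lambda_1<0$. For $0<\xi\le\frac12$ and $t=\cos\pi\xi$, the operator $L_\xi$ has a kernel if and only if $t\|T\|=1$. The kernel is then one-dimensional and (7) holds.

*Proof.* Let $\mathbf T(f,g)=(Tg,T^*f)$. This operator is self-adjoint and has symmetric spectrum. The quadratic form of $I+\mathbf T$ is $Q(f+g)$. By density, its negative index equals that of $Q$ on $\mathcal X$. Thus $\|T\|=1$ if $\lambda_1\ge0$. If $\lambda_1<0$, the spectrum of $\mathbf T$ below $-1$ consists of the simple eigenvalue $-\|T\|$.

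By Lemma 4 and harmonic extension, $\ker L_\xi$ is isomorphic to the kernel of the analogue of $Q$ on the full cell $(-\pi,\pi)\times(-h,0)$, under the condition $U(\pi,\beta)=e^{2\pi i\xi}U(-\pi,\beta)$. Each such $U$ has a unique representation

$$U(\pm\alpha,\beta)=f+e^{\pm i\pi\xi}g\qquad(0<\alpha<\pi)$$

with $(f,g)$ in the complexification of $V_1\times V_2$. The form becomes $2\mathcal Q_t$, where

$$\mathcal Q_t(f,g)=Q(f)+Q(g)+2t\operatorname{Re}Q(f,g).$$

Its kernel is described by

$$Q(f+tg,\cdot)=0\text{ on }V_1,\qquad Q(tf+g,\cdot)=0\text{ on }V_2.\tag{9}$$

Testing with $\phi$ gives $\ell_0(f)+t\ell_\pi(g)=0=t\ell_0(f)+\ell_\pi(g)$. Since $t<1$, both $f$ and $g$ lie in $V_c$. Their classes then form an element of $\ker(I+t\mathbf T)$.

Conversely, take representatives of an element of that kernel. The two functionals in (9) are then $c_1\ell_0$ and $c_2\ell_\pi$. By (8), adding $(d_1\phi,d_2\phi)$ subtracts $(d_1+td_2,\ td_1+d_2)$ from $(c_1,c_2)$. So exactly one choice of representatives satisfies (9). This proves $\ker L_\xi\cong\ker(I+t\mathbf T)$.

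To prove (7), fix $\Phi$ and vary $\xi$. The function $P^{-1}(e^{i\xi\alpha}\Phi)$ determines a smooth curve $(f_\xi,g_\xi)$, and

$$2\pi\langle\bar\Phi L_\xi\Phi\rangle=-4B\,\mathcal Q_{\cos\pi\xi}(f_\xi,g_\xi).$$

At the kernel, the derivative of $(f_\xi,g_\xi)$ contributes nothing. The derivative of the right side is therefore a nonzero multiple of $2\operatorname{Re}Q(f,g)=-(Q(f)+Q(g))/t\ne0$. ∎

The functions $f,g$ in (9) are smooth solutions and may be taken real. They decay exponentially if $h=\infty$. They satisfy

$$f_\alpha=-tg_\alpha\text{ on }\Sigma_0,\qquad g_\alpha=-tf_\alpha\text{ on }\Sigma_\pi.\tag{10}$$

### 3.3. Nodal arguments

A *nodal domain* of a smooth function $v\in V$ is a component $\mathcal D$ of $\{v\ne0\}$ in $\bar\Omega$. We write $v_{\mathcal D}=v1_{\mathcal D}\in V$. We use three elementary facts:

- $Q(v_{\mathcal D})=Q(v,v_{\mathcal D})$;
- different domains give $Q$-orthogonal functions;
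- $Q(v_{\mathcal D})>0$ if $\mathcal D$ misses the top.

Related nodal arguments for Stokes waves appear in [K2]. The next lemma is an oscillation argument in the style of Gantmacher and Krein.

**Lemma 8.** Let $s$ be good, with $\lambda_1<0\le\lambda_2$, and let the real pair $(f,g)\ne0$ solve (9) with $t=1/\|T\|$. Then $g_\alpha/\phi_\alpha$ is strictly monotone on $\Sigma_0$, and $f_\alpha/\phi_\alpha$ is strictly monotone on $\Sigma_\pi$.

*Proof.* Let $\mathcal P_2$ be the set of nonzero classes $u\in\mathcal X_2$ of smooth solutions such that $(\beta-\beta_0)u\ge0$ on $\Sigma_\pi$ for some $\beta_0$. Define $\mathcal P_1\subset\mathcal X_1$ in the same way, using $\Sigma_0$. These traces are nonzero, because a solution in $V_1\cap V_2$ is a multiple of $\phi$.

*Step 1. If $u\in\mathcal P_2$, then $w=u_\alpha/\phi_\alpha$ is strictly increasing on $\Sigma_0$.*

For any $c$, every nodal domain of $u-c\phi$ meets $\Sigma_\pi$. Otherwise the restriction to that domain would be an element of $V_1\cap V_2$ with $Q=0$. It would then be a multiple of $\phi$, and so would $u$.

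Suppose $\beta_1<\beta_2$ and $w(\beta_1)>c>w(\beta_2)$. Then an arc on which $u-c\phi>0$ joins $(0,\beta_1)$ to $\Sigma_\pi$ above $\beta_0$. An arc on which $u-c\phi<0$ joins $(0,\beta_2)$ to $\Sigma_\pi$ below $\beta_0$. The arcs must cross, which is impossible.

So $w$ is nondecreasing. It is analytic, and it is nonconstant by uniqueness for the Cauchy problem. Hence it is strictly increasing.

*Step 2. $-T\mathcal P_2\subset\mathcal P_1$.*

Let $v=-Tu$. This is a solution, and

$$Q(v,\cdot)=\int_{\Sigma_0}(w-c)\,\phi_\alpha\,(\cdot)\quad\text{on }V_1 .$$

By (8), we can give $c$ any value by choosing the representative of $v$. For $c=0$ the function $v+u$ has zero Neumann data on $\Sigma_0$. So $v$ is smooth and its trace on $\Sigma_0$ is analytic. Also $v\ne0$ in $\mathcal X_1$, because $w$ is nonconstant.

If $v\notin\mathcal P_1$, there is a point $\beta_1$ of $\Sigma_0$ with $v>0$ just below it and $v<0$ just above it. Choose $c=w(\beta_1)$, and let $\mathcal D_+,\mathcal D_-$ be the two corresponding nodal domains. If $\mathcal D_+$ meets $\Sigma_0$ only below $\beta_1$, then $Q(v_{\mathcal D_+})<0$. If $\mathcal D_-$ meets it only above $\beta_1$, then $Q(v_{\mathcal D_-})<0$.

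Suppose $\mathcal D_-$ meets $\Sigma_0$ below $\beta_1$. An arc in $\mathcal D_-$ from that point to a point just above $\beta_1$ encloses $\mathcal D_+$. Then $\mathcal D_+$ misses the top and meets $\Sigma_0$ only below $\beta_1$. This makes $Q(v_{\mathcal D_+})$ both positive and negative. In the same way, $\mathcal D_+$ cannot meet $\Sigma_0$ above $\beta_1$.

Hence $Q$ is negative definite on the span of $v_{\mathcal D_+}$ and $v_{\mathcal D_-}$. That span meets $V_1\cap V_c$ nontrivially, which contradicts goodness.

*Step 3.* By symmetry, Steps 1 and 2 hold with the sides interchanged. So $T^*T\mathcal P_2\subset\mathcal P_2$. The top eigenspace of $T^*T$ is spanned by $g$, with eigenvalue $t^{-2}$.

Some $u\in\mathcal P_2$ has $Q(g,u)\ne0$. To see this, use the solutions $u$ whose trace on $\Sigma_\pi$ is a difference of two disjoint bump functions with $\ell_\pi(u)=0$. They exist by orthogonal projection in $\mathcal X_2$. If all were orthogonal to $g$, then $g_\alpha/\phi_\alpha$ would be constant on $\Sigma_\pi$, and so $Q(g)=0$.

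For such $u$, the iterates $(t^2T^*T)^ju\in\mathcal P_2$ converge to a nonzero multiple of $g$. The sign condition on traces passes to the limit. After a change of sign, $g\in\mathcal P_2$ and $f=-tTg\in\mathcal P_1$. Step 1 finishes the proof. ∎

**Lemma 9.** If $s$ is good, then $\lambda_2(s)\ne0$.

*Proof.* Let $\mathcal R=\{v\in V_c:Q(v,\cdot)=0\text{ on }V_c\}$. Each $v\in\mathcal R$ satisfies $Q(v,\cdot)=-a\ell_0-b\ell_\pi$ on $V$ for some $a,b$.

Take $v\in\mathcal R\setminus\mathbb R\phi$. After subtracting $a\phi$ and possibly changing sign, we have $a=0$ and $b\ge0$. Then $v$ is a smooth solution with zero Neumann data on $\Sigma_0$. Its trace there is nonzero, and it changes sign because $\ell_0(v)=0$.

For every nodal domain, $Q(v_{\mathcal D})=-b\ell_\pi(v_{\mathcal D})$. This has two consequences.

**(a)** Every positive domain meets the top.

**(b)** At most one domain misses $\Sigma_\pi$. Such a domain meets both the top and $\Sigma_0$.

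For (b), a domain missing $\Sigma_\pi$ has $Q(v_{\mathcal D})=0$, so it meets the top. Two such domains, or one that also misses $\Sigma_0$, would give a nonzero element of $V_1\cap V_c$ with $Q=0$. This element vanishes somewhere in $\Omega$, so it is not a multiple of $\phi$. That contradicts goodness.

By (a), any point of $\Sigma_0$ where $v>0$ is joined to the top by a positive arc. This arc cuts off a region containing the corner $(0,0)$. We deduce two more facts.

**(c)** $v(0,0)\ne0$.

Otherwise $v_\beta(0,0)=0$. By Hopf's lemma for the even extension, $v$ then takes both signs arbitrarily near the corner. A negative domain inside a positive arc misses $\Sigma_\pi$. By (b) it contains an arc from $\Sigma_0$ to the top. That arc encloses a positive domain, which also misses $\Sigma_\pi$. This contradicts (b).

**(d)** The sign pattern $+,-,+$ does not occur along $\Sigma_0$, and the pattern $-,+,-$ does not occur along $\Sigma_\pi$.

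For the first statement, a positive arc from the lowest of the three points to the top encloses the domain of the middle point. By (b), that domain reaches the top, so it encloses the domain of the highest point. This contradicts (b). The second statement is the first one applied to $b\phi-v$, with the sides interchanged.

Now suppose $\lambda_2=0$. If also $\lambda_1=0$, the elements of $\mathcal R$ with $a=0$ form a space of dimension at least two. A nonzero one vanishes at $(0,0)$, contrary to (c).

So $\lambda_1<0$. Take $v$ as above and $(f,g)$ as in Lemma 8. We have $Q(v,tf+g)=Q(v,f+tg)=0$. Green's formula and (10) turn this into

$$\int_{\Sigma_0}g_\alpha v=0=\int_{\Sigma_\pi}f_\alpha v .$$

Together with $\ell_0(v)=\ell_\pi(v)=0$ and Lemma 8, this forces $v$ to change sign at least twice on each side. By (d), the pattern $-,+,-$ occurs on $\Sigma_0$, and $\Sigma_\pi$ has a positive point below all its negative points.

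Join that point to the top by a positive arc. It follows that no negative domain meets both sides. Next join the middle, positive point on $\Sigma_0$ to the top. This separates the two negative points on $\Sigma_0$. Hence two domains miss $\Sigma_\pi$, contrary to (b). ∎

### 3.4. Proof of Theorem 5

By Lemma 6, $s=0$ is good. Let $[0,s^\dagger)$ be the maximal interval of good values. By Lemma 9 and continuity, $\lambda_2>0$ on it. So $s^\dagger<\infty$, again by Lemma 6. Put

$$\varkappa(s)=\pi^{-1}\arccos(1/\|T_s\|).$$

This function is continuous on $[0,s^\dagger)$. By Lemma 7, it remains only to show that $\|T_s\|\to\infty$ as $s\uparrow s^\dagger$.

At $s^\dagger$ the form $Q$ is nonnegative on both $\mathcal X_i$ and has a nonzero null vector, say $f\in\mathcal X_1$. Suppose $Q(f,\cdot)$ vanished on $\mathcal X_2$. Then $f\in\mathcal R$ by density. So $f-b\phi$ would have zero Cauchy data on $\Sigma_\pi$ for some $b$, and $f$ would be a multiple of $\phi$.

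Hence $Q(f,g)\ne0$ for some $g\in\mathcal X_2$. Extend $f$ and $g$ continuously to nearby $s$. Then

$$\|T_s\|\ge\frac{|Q(f,g)|}{\sqrt{Q(f)Q(g)}}\to\infty .\qquad∎$$

### 3.5. Nondegeneracy

At a Stokes wave $y$, let $J=-i\big(y\,m'(D)+m'(D)\,y\big)$, with $m'(0)=0$. This operator is real and antisymmetric.

**Proposition 10.** There is a set $\mathcal E_h$, with no accumulation point in $(0,\frac12)$, such that for each $\kappa\in(0,\frac12)\setminus\mathcal E_h$ some Stokes wave $y$ has the following properties.

- **(H1)** $L_\xi$ is invertible for $\xi\notin\mathbb Z+\{0,\pm\kappa\}$. Moreover $\ker L_\kappa=\mathbb C\Phi$, and (7) holds.
- **(H2)** There are a real even periodic $\dot y$ and a constant $\dot\mu$ with $L\dot y=\dot\mu$ and $\langle\overline{e^{i\kappa\alpha}\Phi}\,M(\dot y,e^{i\kappa\alpha}\Phi)\rangle\ne0$.
- **(H3)** The map $(u,c)\mapsto L_0u-c$, for $u$ even and $c$ constant, is onto the even functions. Its kernel is therefore one-dimensional.
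- **(H4)** With $e=y'$, the only solution $(w,b,p)\in H^1(\mathbb T)\times\mathbb C^2$ of the following system is zero:
$$L_0w+bJe+pe=0,\qquad \langle wJe\rangle+b\langle ye\,m''(D)e\rangle=0,\qquad\langle we\rangle=0 .$$

Condition (H2) is the counterpart of the parameter condition (ND) of [PV].

*Proof.* Let $\mathcal O=\{s:0<\varkappa(s)<\frac12\}$. Theorem 5 gives (H1) on $\mathcal O$, with $\kappa=\varkappa(s)$.

By (7) and the implicit function theorem for a simple eigenvalue, $\varkappa$ is analytic on $\mathcal O$ in each local analytic parameter of the branch. With dots denoting derivatives in that parameter, $L\dot y=\dot\mu$ and

$$\dot\varkappa\,\langle\bar\Phi\,\partial_\xi L_\xi\Phi\rangle+\langle\bar\Phi\,\dot L_\kappa\Phi\rangle=0 .$$

So (H2) holds wherever $\dot\varkappa\ne0$. The function $\varkappa$ is nonconstant on each component of $\mathcal O$, since it tends to $0$ or $\frac12$ at the ends. Hence (H2) fails only on a set with no accumulation point in $\mathcal O$.

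Conditions (H3) and (H4) state that certain locally analytic Fredholm families are surjective. Each therefore fails either for all $s>0$ or on a set with no accumulation point in $(0,\infty)$. It suffices to check them for small $s>0$. At $s=0$ the function $y$ is constant and $L=2y(K-m(1))$.

For (H4), we may replace $e$ by $e/s$, which tends to a nonzero multiple of $\sin\alpha$. At $s=0$, $J\sin\alpha$ is a nonzero multiple of $\cos\alpha$. The first equation then gives $b=p=0$ and $w\in\operatorname{span}(\cos,\sin)$. The other two give $w=0$. The system has index zero, so it stays invertible for small $s$.

If (H3) failed along a sequence $s\to0$, there would be even unit vectors $u_s\in\ker L_0$ of mean zero. A subsequence tends to a nonzero multiple of $\cos\alpha$. Since $L1=1+(2K+1/h)y_s$, we get

$$\big\langle u_s\,(2K+1/h)(y_s-\langle y_s\rangle)/s\big\rangle=0 .$$

But $(y_s-\langle y_s\rangle)/s$ also tends to a nonzero multiple of $\cos\alpha$. This is a contradiction.

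Let $\mathcal E_h$ be the image under $\varkappa$ of the exceptional points of $\mathcal O$. Preimages of compact subsets of $(0,\frac12)$ are compact in $\mathcal O$, so $\mathcal E_h$ has the required property. ∎

## 4. A KAM theorem for Babenko's equation

Fix a Diophantine $\kappa$ and a Stokes wave $(y^0,\mu^0)$ satisfying (H1)–(H4). On $\mathbb T^2$ put

$$\omega=(1,\kappa),\qquad \partial=\omega\cdot\nabla,\qquad K=m(-i\partial).$$

Regard $y^0$ as a function of $\theta_1$, and write $L^0$ for the linearisation there. *Fibre $l$* is the span of the Fourier modes with $j_2=l$. On it, $L^0$ acts as $L_{l\kappa}$. Choose $\Phi$ with real Fourier coefficients. Then

$$n=2\operatorname{Re}\big(e^{i\theta_2}\Phi(\theta_1)\big)$$

is even under $\theta\mapsto-\theta$, and $L^0n=0$.

With $|j|=|j_1|+|j_2|$, we use the norms

$$\|u\|_{\sigma,r}=\sum_j(1+|j|)^re^{\sigma|j|}|u_j|,\qquad\|u\|_\sigma=\|u\|_{\sigma,0}.$$

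Let $A_\sigma$ be the Banach algebra with norm $\|\cdot\|_\sigma$, and let $A^1_\sigma=\{u:u,\partial u\in A_\sigma\}$. Define $\partial^{-1}$ to be zero on constants. For $0<d<\sigma\le1$ we have $\|\partial^{-1}u\|_{\sigma-d}\le Cd^{-\tau}\|u\|_\sigma$.

**Theorem 11.** For some $\sigma>0$ there is a real-analytic curve $\epsilon\mapsto(y^\epsilon,\mu^\epsilon)\in A_\sigma^1\times\mathbb R$ of real even solutions of (2), with $y^\epsilon=y^0+\epsilon n+O(\epsilon^2)$.

The proof uses the angle derivatives of an approximate solution as a frame, as in Lagrangian KAM theory [SZ]. A related factorisation at the flat gravity–capillary state is used in [HXC].

We first record a regularity fact. The operator $L_\xi$ equals $2y^0m(D+\xi)$ plus a bounded operator. So it is Fredholm of index zero in $L^2(\mathbb T)$, and also in the one-variable space $A_\sigma$ for small $\sigma\ge0$. Its $L^2$ kernel contains its $A_\sigma$ kernel and annihilates its $A_\sigma$ range. Comparing dimensions, the kernels coincide and the range is their orthogonal complement. Hence $u$ is analytic whenever $L_\xi u$ is. In particular $n$ and $\dot y$ are analytic.

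### 4.1. Nonlocal Wronskians

Write $m[a,b]$ and $m[a,b,c]$ for divided differences. If $a\ne0$ and no repeated node is zero, then

$$|m[a,b]|\le C,\qquad |m[a,b,c]|\le C(1+|a|^{-1}).\tag{11}$$

For $h<\infty$ this holds because $m'$ and $m''$ are bounded. For $m=|\cdot|$, the second difference vanishes unless two nodes have opposite signs. In that case it is at most $2/(\max-\min)\le2/|a|$.

Let $e,e'$ have mean zero. Define multilinear operators by the following symbols, where $\eta,\eta',\xi$ are the frequencies $\omega\cdot j$ of $e,e',u$:

$$\Gamma(e,u):\ -i\,m[\eta,\eta+\xi],\qquad \mathcal W(e,u):\ -i\,m[-\eta,\xi],\qquad \mathcal B(e,e',u):\ -m[-\eta,\eta',\eta'+\xi].$$

By (11), $\Gamma$ and $\mathcal W$ are bounded on $A_\sigma\times A_\sigma$, and

$$\|\mathcal B(e,e',u)\|_\sigma\le C\|e\|_{\sigma,\tau}\|e'\|_\sigma\|u\|_\sigma .$$

There is no loss in the argument $u$. Comparing symbols gives

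$$K(ae)=aKe+\Gamma(e,\partial a),\qquad eKu-uKe=\partial\mathcal W(e,u),$$
$$\mathcal W(e,ae')=a\mathcal W(e,e')+\mathcal B(e,e',\partial a).$$

Now let $y=y^0+\epsilon v$ with $v$ even, and put

$$e_1=\partial_{\theta_1}y,\qquad e_2=\partial_{\theta_2}v .$$

The functions $e_i$ and $ye_i$ are odd, so they have mean zero. Define

$$C_ib=y\Gamma(e_i,b)+\Gamma(ye_i,b),\qquad W_iu=\mathcal W(ye_i,u)+\mathcal W(e_i,yu),$$
$$B_{ik}b=\mathcal B(ye_i,e_k,b)+\mathcal B(e_i,ye_k,b).$$

These operators preserve parity. For the linearisation $L$ at $y$ we obtain

$$L(ae_i)=aLe_i+C_i\partial a,\qquad e_iLu-uLe_i=\partial W_iu,\qquad W_i(ae_k)=aW_ie_k+B_{ik}\partial a.\tag{12}$$

### 4.2. An augmented operator without small divisors

Let $\Lambda=\{j\in\mathbb Z^2:|\omega\cdot j|\le\delta\}$, and let $\Pi$ be the projection onto these modes. For $w\in A^1_\sigma$ and $b,p\in(\Pi A_\sigma)^2$, define

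$$\mathcal A(w,b,p)=\Big(Lw+\sum_k(C_kb_k+p_ke_k),\ \ \Pi\big(W_iw+\sum_kB_{ik}b_k\big)_{i=1,2},\ \ \Pi(e_iw)_{i=1,2}\Big).$$

Its values lie in $A_\sigma\times(\Pi A_\sigma)^4$.

**Lemma 12.** There are $\delta,\sigma_0,\rho>0$ such that $\mathcal A$ is invertible, with uniformly bounded inverse, whenever

$$0\le\sigma\le\sigma_0,\qquad|\epsilon|\le\rho,\qquad\|v-n\|_{\sigma,\tau+2}\le\rho.\tag{13}$$

*Proof.* Let $\mathcal A^0$ be the operator at $\epsilon=0$, $v=n$. By §4.1, $\mathcal A-\mathcal A^0=O(\rho)$. So it suffices to treat $\mathcal A^0$. For this operator, $e_1$ lies in fibre $0$ and $e_2=\partial_{\theta_2}n$ lies in fibres $\pm1$. We first take $\sigma=0$.

*Block structure.* For small $\delta$, distinct points of $\Lambda$ have second coordinates at least 3 apart. Then $\mathcal A^0$ is an $\ell^1$ direct sum of blocks of two kinds.

- For each $j\in\Lambda$ there is a block in which $w$ lies in fibres $j_2-1,j_2,j_2+1$, and $b,p$ are multiples of $e^{ij\cdot\theta}$.
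- On each remaining fibre $l$, the operator is $L_{l\kappa}$, and $l\kappa$ is at distance more than $\delta$ from $\mathbb Z+\{0,\pm\kappa\}$.

Blocks of the second kind have uniformly bounded inverses, by (H1) and compactness.

After conjugation by $e^{ij\cdot\theta}$, a block of the first kind depends only on $\xi=\omega\cdot j$. By (11) and dominated convergence, it tends in norm to the block $j=0$ as $\xi\to0$. That block is Fredholm of index zero. For small $\delta$ it therefore suffices to prove that the block $j=0$ is injective.

*The block $j=0$.* From the symbols,

$$C_i1=Je_i,\qquad\langle W_iw\rangle=-\langle wJe_i\rangle,\qquad\langle B_{11}1\rangle=-\langle y^0e_1\,m''(D)e_1\rangle .$$

Also $\langle B_{12}1\rangle=\langle B_{21}1\rangle=0$. So the homogeneous system splits in two. The part in fibre $0$ is the system in (H4). The part in fibres $\pm1$ is

$$L^0w+b_2Je_2+p_2e_2=0,\qquad\langle wJe_2\rangle=b_2\langle B_{22}1\rangle,\qquad\langle we_2\rangle=0 .$$

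Pairing the first equation with $e_2$ gives $p_2=0$. By (7),

$$\langle nJe_2\rangle=2\langle\bar\Phi\,\partial_\xi L_\xi\Phi\rangle\ne0,$$

so pairing it with $n$ gives $b_2=0$. Then $w\in\operatorname{span}(n,e_2)$, and the last two equations give $w=0$.

*Exponential weights.* Compose $\mathcal A^0$ with $(1+|\partial|)^{-1}$ in the variable $w$. This gives an invertible matrix $\mathcal M$ on an $\ell^1$ space whose coordinates are labelled by lattice points. Since the coefficients are analytic,

$$\sup_{j'}\sum_j|\mathcal M_{jj'}|e^{\sigma_1|j-j'|}<\infty\quad\text{for some }\sigma_1>0 .$$

The matrix $(\mathcal M_{jj'}e^{i\zeta\cdot(j-j')})$ is therefore holomorphic in $\zeta\in\mathbb C^2$ near $0$, and invertible there. Its inverse has entries $(\mathcal M^{-1})_{jj'}e^{i\zeta\cdot(j-j')}$ for real $\zeta$, hence for all small $\zeta$.

Taking $\zeta=i\sigma_0(\pm1,\pm1)$ shows that $\mathcal M^{-1}$ satisfies the same weighted bound with $\sigma_0$ in place of $\sigma_1$. So it is uniformly bounded for $0\le\sigma\le\sigma_0$. ∎

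### 4.3. The Newton step

**Lemma 13.** After decreasing $\rho$, the following holds. Assume (13), $\epsilon\ne0$ and $0<3d<\sigma$, and suppose $\|F(y)-\mu\|_\sigma\le|\epsilon|^2\mathsf e$. Then there are an even $v_+$ and a constant $\mu_+$ with

$$\|v_+-v\|_{\sigma-3d,\tau+2}+|\mu_+-\mu|\le Cd^{-3\tau-2}\mathsf e,$$
$$\|F(y^0+\epsilon v_+)-\mu_+\|_{\sigma-3d}\le C|\epsilon|^2d^{-6\tau-4}\mathsf e^2 .$$

*Proof.* Let $E=F(y)-\mu$, and write $\|E\|=\|E\|_\sigma$. For constants $(\gamma,c,t)$ to be chosen, set

$$f=-E+c-tM(v,\dot y),\qquad g_i=\Pi\partial^{-1}(e_if)+\gamma\delta_{i1}.$$

Solve $\mathcal A(w,b,p)=(f,g,0)$. By uniqueness and parity, $w$ and $b$ are even and $p$ is odd. Since $e_if$ is odd, we have $\partial g_i=\Pi(e_if)$.

*Choice of the constants.* We need $\langle b\rangle=0$. The linear part of the affine map $(\gamma,c,t)\mapsto\langle b\rangle$ is a $2\times3$ matrix. It is within $O(\rho)$ of its value at $\epsilon=0$, $v=n$.

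At that value, the data of the linear part lie in the block $j=0$, with $g=(\gamma,0)$. If $\langle b\rangle=0$, then $b=p=0$ and

$$L^0w=c-tM(n,\dot y).$$

Pairing with $n$ and using (H2) gives $t=0$. By (H3), the constant $c$ and the fibre-$0$ part of $w$ range over a one-dimensional space. They determine $\gamma=-\langle wJe_1\rangle$. So the kernel of the matrix has dimension at most one, and the matrix is onto.

Fix a real plane on which this matrix is invertible. For small $\rho$ there is a unique $(\gamma,c,t)$ in that plane, or in its complexification, with $\langle b\rangle=0$. By Lemma 12, all of $\gamma,c,t,w,b,p$ are bounded at width $\sigma-d$ by $Cd^{-\tau}\|E\|$.

*The correction.* Put $a_k=\partial^{-1}b_k$ and $u=w+\sum a_ke_k$. Then $u$ is even, and

$$\|a\|_{\sigma-2d}+\|u\|_{\sigma-2d}\le Cd^{-2\tau}\|E\| .$$

By (12),

$$Lu=f+R,\qquad R=\sum_k(a_kLe_k-p_ke_k),\qquad \Pi W_iu=g_i+\Pi\sum_ka_kW_ie_k.\tag{14}$$

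*The remainder $R$ is quadratic.* Translation invariance gives $Le_1=\partial_{\theta_1}E$ and $Le_2=\epsilon^{-1}\partial_{\theta_2}E$. The function $W_ie_k$ is odd, so by (12) it equals $\partial^{-1}(e_iLe_k-e_kLe_i)$. Hence

$$\|Le_i\|_{\sigma-2d}+\|W_ie_k\|_{\sigma-2d}\le C|\epsilon|^{-1}d^{-\tau-1}\|E\| .$$

Apply $\partial$ to the last identity in (14) and use (12). The terms $\Pi(e_if)$ cancel, leaving

$$\Pi\sum_ke_ie_kp_k=\Pi\Big(e_i\sum_ka_kLe_k-uLe_i\Big)-\partial\Pi\sum_ka_kW_ie_k .$$

At $\epsilon=0$, $v=n$, the left side equals $\langle e_i^2\rangle p_i$, by the spacing of $\Lambda$. So for small $\rho$ it is a uniformly invertible operator applied to $p$. Since $\partial\Pi$ is bounded, we conclude that

$$\|p\|_{\sigma-2d}+\|R\|_{\sigma-2d}\le C|\epsilon|^{-1}d^{-3\tau-1}\|E\|^2 .$$

*Moving along the Stokes branch.* We have $L\dot y=\dot\mu+\epsilon M(v,\dot y)$. Put

$$\hat u=u+t\dot y/\epsilon,\qquad\mu_+=\mu+c+t\dot\mu/\epsilon,\qquad v_+=v+\hat u/\epsilon .$$

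Then

$$F(y+\hat u)-\mu_+=R+\tfrac12M(\hat u,\hat u),\qquad\|\hat u\|_{\sigma-3d,\tau+2}\le C|\epsilon|^{-1}d^{-3\tau-2}\|E\| .$$

Both estimates follow. ∎

### 4.4. Proof of Theorem 11

The even function $M(n,n)$ lies in fibres $0$ and $\pm2$. By (H1) and (H3), there are a real even analytic $y_2$ and a real constant $\mu_2$ with

$$L^0y_2-\mu_2=-\tfrac12M(n,n).$$

Decrease $\sigma_0$ if necessary, and start from $v_0=n+\epsilon y_2$ and $\mu^0+\epsilon^2\mu_2$. The error is $O(\epsilon^3)$, so $\mathsf e_0=O(|\epsilon|)$.

Apply Lemma 13 repeatedly, with $d_i=2^{-i}\sigma_0/12$ and $\sigma_{i+1}=\sigma_i-3d_i\ge\sigma_0/2$. With $r=6\tau+4$ we get

$$\mathsf e_{i+1}\le C2^{ri}\mathsf e_i^2 .$$

If $C\mathsf e_0\le2^{-r}$, induction gives $\mathsf e_i\le2^{-ri}\mathsf e_0$. The corrections to $v$ then sum to at most

$$C\sum_i2^{ri/2}\mathsf e_i=O(|\epsilon|).$$

So (13) persists for small $\epsilon$, and the iteration converges to a solution with $v=n+O(\epsilon)$.

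Every step is valid for complex $\epsilon$ in a small punctured disc. Each is holomorphic in $\epsilon$ and real for real $\epsilon$. The convergence is uniform, so the limit is holomorphic and bounded. Its singularity at $\epsilon=0$ is therefore removable. ∎

## 5. Proof of the main results

*Proof of Theorem 1.* Take $y^\epsilon$ from Proposition 10 and Theorem 11. For each $\theta^0$, the function $y^\epsilon(\theta^0+\omega\alpha)$ solves (2) on the line. The inequalities $y<0$ and $\inf\operatorname{Re}z'>0$ persist for small $\epsilon$. By §2.1 we obtain a solution of (1) without stagnation points.

On the torus put

$$x'=1+Ky^\epsilon,\qquad k_\epsilon=\langle x'\rangle^{-1},\qquad\Psi_\epsilon(\theta)=\theta+k_\epsilon\,\omega\,\partial^{-1}x'(\theta).$$

If $h=\infty$, then $k_\epsilon=1$. The map $\Psi_\epsilon$ is odd, analytic and homotopic to the identity. Its Jacobian is $k_\epsilon x'>0$. Hence it is a diffeomorphism of $\mathbb T^2$.

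With a suitable real constant in $z$, we have

$$\Psi_\epsilon(\theta^0+\omega\alpha)=\theta^0+k_\epsilon\omega\operatorname{Re}z(\alpha).$$

So $H_\epsilon=y^\epsilon\circ\Psi_\epsilon^{-1}$ satisfies statements 1 and 2.

The function $H_0$ is even and strictly decreasing in $\theta_1\in(0,\pi)$. Its Fourier coefficient at $(1,0)$ is therefore nonzero. Differentiate $H_\epsilon\circ\Psi_\epsilon=y^\epsilon$ at $\epsilon=0$. With $x',y',z'$ now those of the Stokes wave,

$$(\partial_\epsilon H)\circ\Psi_0=n-\frac{y'}{x'}\,\mathcal Cn=\frac{|z'|^2}{x'}P^{-1}n\ne0 .$$

Since $\Psi_0$ commutes with translations in $\theta_2$, the function $\partial_\epsilon H$ lies in fibres $\pm1$. So for small $\epsilon\ne0$, the Fourier support of $H_\epsilon$ contains $(1,0)$ and some $(j_1,1)$. These two points generate $\mathbb Z^2$.

Finally, suppose the surface is symmetric about $X_0$, and put $\theta^1=\theta^0+k_\epsilon\omega X_0$. By density of the orbit, $H_\epsilon$ is even about $\theta^1$. It is also even about $0$, so it is invariant under translation by $2\theta^1$. Its Fourier support generates $\mathbb Z^2$, so $2\theta^1=0$. Thus $\theta^0$ lies on one of four lines of direction $\omega$, and these form a null set. ∎

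*Proof of Corollary 2.* The $GL_2(\mathbb Z)$ orbit of $k_2/k_1$ is dense in $\mathbb R$ and consists of Diophantine numbers. So the module $\mathbb Zk_1+\mathbb Zk_2$ has a basis whose ratio lies in $(0,\frac12)\setminus\mathcal E_h$. Apply Theorem 1, and then the scaling

$$(X,Y,\psi)\mapsto(aX,aY,a^{3/2}\psi),$$

which preserves (1). In deep water choose $a$ to match the wave numbers. In finite depth choose it to match the mean depth. ∎
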